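\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\aA}{\mathcal{A}}
\newcommand{\dD}{\mathcal{D}}
\newcommand{\hH}{\mathcal{H}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\pP}{\mathcal{P}}
\newcommand{\tT}{\mathcal{T}}
\newcommand{\uU}{\mathcal{U}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\Ree}{Re}
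\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{The noncommutative MMP for all projective surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be any smooth complex projective surface. We prove that Iritani's quantum central charge, started at a general point near the large volume limit, lifts to a quasi-convergent path of Bridgeland stability conditions. The path begins in the geometric chamber, performs the minimal model program with scaling one step at a time, and satisfies Halpern-Leistner's spanning condition. We also prove his proposal for the truncated quantum differential equation of every birational contraction of $X$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $X$ be a smooth projective surface with an ample class $\omega$. The minimal model program (MMP) with scaling follows the ray $\omega+sK_X$ and contracts the curves whose degree reaches zero. By \cite{Orl}, each contraction gives a semiorthogonal decomposition of the derived category.

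The noncommutative MMP of Halpern-Leistner \cite{HL} predicts that quantum cohomology produces these decompositions by itself. A solution of the quantum differential equation is a path of central charges. It should lift to a \emph{quasi-convergent} path in $\Stab(X)$, and such a path decomposes $\dD^b(X)$ \cite{HLJR}. There is a preferred solution, the central charge $Z_\tau$ that Iritani \cite{Iri09} defined using the Gamma class.

\begin{question}[cf.\ {\cite[Proposal III]{HL}}]\label{q}
Does $t\mapsto Z_{\tau+c_1(X)\log t}$ lift to a quasi-convergent path that starts in the geometric chamber and satisfies the spanning condition?
\end{question}

Karube \cite{Kar} treated the blowup of one point. He found quasi-convergent paths from the geometric chamber whose central charges solve the truncated equation of the blowup. These central charges do not come from a fundamental solution, and the spanning condition is not considered there. We answer Question \ref{q} for every surface.

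\subsection{Main results}
Let $\omega\in\NS(X)_\bbR$ be ample, and write the birational steps of its MMP as
\[
X=X_0\to X_1\to\dots\to X_n .
\]
Let $\omega_i$ be the pushforward of $\omega$ to $X_i$, and let $s_{i+1}=\sup\{s: \omega_i+sK_{X_i}\text{ is nef}\}$. We call $\omega$ \emph{general} if $\omega_i+s_{i+1}K_{X_i}$ vanishes on only one ray of the Mori cone whenever $s_{i+1}<\infty$. This excludes countably many hyperplanes, and every MMP of $X$ comes from a general $\omega$. We then have $0=s_0<s_1<\dots<s_{n+1}=:s_*$, and there are three possible outcomes.
\begin{itemize}
\item[(N)] $K_{X_n}$ is nef and $s_*=\infty$.
\item[(P)] $X_n=\bbP^2$. We write $l$ for the class of a line.
\item[(R)] $X_n$ is a $\bbP^1$-bundle over a curve $C$ of genus $g$. We write $F$ for the fibre class, and $h$ for the rational class with $h^2=0$ and $h\cdot F=1$.
\end{itemize}
Let $C_j\subset X_{j-1}$ be the $j$-th exceptional curve and $e_j$ its total transform on $X$. We call $B\in\NS(X)_\bbR$ \emph{general} if $B\cdot d\notin\frac14\bbZ$ for those of the classes $d=e_j,l,F,h$ that occur. Let $k_j$ be the integer nearest to $B\cdot e_j$. We call $j$ \emph{left} if $B\cdot e_j<k_j$, and \emph{right} otherwise. Let $S_j$ be the pullback of $\oO_{C_j}(-1)$ for left $j$, and of $\oO_{C_j}$ for right $j$. Orlov's theorem gives
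\begin{equation}\label{eq:sod}
\dD^b(X)=\big\langle\, S_j\ (j\text{ left, increasing}),\ \dD^b(X_n),\ S_j\ (j\text{ right, decreasing})\,\big\rangle\otimes\oO\big(-\textstyle\sum k_je_j\big).
\end{equation}

\begin{thm}\label{thm:main}
Let $X$ be a smooth projective surface, and let $\omega$ and $B$ be general. For all sufficiently large $m$, the quantum product converges along
\[
\tau(t)=-m\omega+2\pi iB+c_1(X)\log t,\qquad t\ge1,
\]
and $Z_{\tau(t)}$ lifts to a path $\sigma_t\in\Stab(X)$ with the following properties.
\begin{enumerate}
\item The stability condition $\sigma_1$ is geometric. There is a constant $A$, independent of $m$, such that for $ms_i+A\le\log t\le ms_{i+1}-A$ the condition $\sigma_t$ is glued from $i$ exceptional objects and a geometric stability condition on $X_i$.
\item The path is quasi-convergent and satisfies the spanning condition.
\item In case \textup{(N)} it induces the decomposition \eqref{eq:sod}. In the other cases it induces a refinement of \eqref{eq:sod}, in which $\dD^b(X_n)$ splits into three exceptional bundles in case \textup{(P)}, into two copies of $\dD^b(C)$ in case \textup{(R)} with $g\ge1$, and into four line bundles in case \textup{(R)} with $g=0$.
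\end{enumerate}
\end{thm}

The blown-up points may be infinitely near, and $X$ may contain infinitely many $(-1)$-curves. Theorem \ref{thm:main} uses the full quantum differential equation. Our second result concerns the truncated relative equation, which is the setting of \cite{Kar}.

\begin{thm}\label{thm:rel}
Let $X\to Y$ be a contraction with a relative MMP $X\to\dots\to X_n$ such that $K_{X_n}$ is nef over $Y$. For example, it may be any birational morphism onto a normal projective surface. Prescribe the integers $k_j$ and the side of each $j$ arbitrarily. Then there is an open set of parameters $\psi$, containing classes with arbitrarily small relatively ample real part, for which the following holds.

The truncated quantum differential equation has a fundamental solution whose central charge lifts to a quasi-convergent path. This path starts in the geometric chamber, satisfies the spanning condition, and induces \eqref{eq:sod}.
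\end{thm}

For $n=1$ the decompositions \eqref{eq:sod} are all the mutations of Orlov's. So Theorem \ref{thm:rel} contains the existence theorem for paths from the geometric chamber in \cite[Section 5]{Kar}, and adds to it a fundamental solution and the spanning condition. We do not compare the decompositions obtained from different MMPs.

\subsection{Relation to existing work}
The program was verified for curves in \cite{HL} and studied for projective spaces in \cite{Zul}. Karube, Robotis and Zuliani \cite{KRZ} treat Grassmannians, quadrics and some cubics. For the first two they reach the geometric region after an isomonodromic deformation. Wu and Zhang \cite{WZ} give an equivariant version of \cite{Kar}. Elagin, Schneider and Shinder \cite{ESS} construct canonical decompositions for surfaces by birational methods, and \cite{KRZ} asks whether a version of their results follows from the noncommutative MMP. Theorem \ref{thm:main} supplies the existence of the paths.

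On the side of quantum cohomology, spectra and Gamma classes of blowups are studied in \cite{GS,MX,SS,HKLS}. We need estimates that are uniform along a whole ray, and we prove them directly.

The wall of a $(-1)$-curve appears in \cite{Tod13,Tod14,TX,Vil,Kar}, and our proof of its support property follows Toda's induction. The wall of a ruling appears in \cite{Uch,Ohm}. Section \ref{sec:nef} uses Li's idea of remembering only one real part of the central charge \cite{Li25}, together with an argument in the style of Langton. Related limits were studied in \cite{Bay09,LLM}.

\subsection{Notation and convention}
Varieties are over $\bbC$, functors are derived, and pullbacks are often omitted. Stability conditions satisfy the support property on the numerical Grothendieck group $\Lambda(X)$. We put $r=\ch_0$, $\ch^B=e^{-B}\ch$ and $\Delta=\ch_1^2-2r\ch_2$. Euler's constant is $\gamma$. Along a path we put $x=\log t$, and a prime denotes $d/dx$. The letter $c$ in $O(e^{-cm})$ is a positive constant that may change from line to line.

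\section{Preliminaries}

\subsection{Stability conditions}
We use the following facts.

\smallskip\noindent(S1) Suppose that $\|v\|\le|Z(v)|$ for all classes $v$ of $\sigma$-semistable objects, where $\|\cdot\|$ is a Euclidean norm. Then $\sigma$ extends to a continuous family over the ball $\|W-Z\|<\frac12$, and semistable classes satisfy $\|v\|\le2|W(v)|$ there \cite{Bri07}, \cite[Theorem 1.2]{Bay19}.

\smallskip\noindent(S2) Two stability conditions with the same central charge and $\pP(0,1]\subset\pP'(-1,2]$ are equal \cite[Section 4]{CP}.

\smallskip\noindent(S3) The heart $\pP(0,1]$ is constant along a path with constant $\Imm Z$. Indeed, let $\sigma'$ be close to $\sigma$ and let $E\in\pP(0,1]$. The part of $E$ with $\sigma'$-phases $>1$ lies in $\pP(\frac12,1]$. If it were nonzero it would have $\Imm Z<0$, which is impossible. So $\pP(\le1)\subset\pP'(\le1)$, and symmetry gives equality.

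\smallskip\noindent(S4) A central charge on a surface with $Z(\pt)=-1$ has a unique expression
\begin{equation}\label{eq:Z}
Z=-\ch_2^B+\alpha r+i(\omega\cdot\ch_1^B-\beta r).
\end{equation}
Let $\uU(X)$ be the open set on which $\omega$ is ample and $\beta^2<2\alpha\omega^2$. It lifts continuously to stability conditions for which all skyscraper sheaves are stable of phase $1$. The heart is the tilt of $\mathrm{Coh}(X)$ at the slope $\omega\cdot\ch_1^B/r=\beta$, and it is Noetherian for rational parameters. A geometric stability condition is determined by its central charge and the phase of points \cite[Section 10]{Bri08}, \cite[Section 6]{MS}, \cite[Section 5]{Del}. Rescaling, we also lift paths in $\bbC^*\uU(X)$. Note that $-\int e^{-B-i\omega}\ch+\,ar$ lies in $\uU(X)$ if $\omega$ is ample and $|a|\le\omega^2/4$.

\smallskip\noindent(S5) On $\bbP^1$, the masses and phases $\phi_1<\phi_2$ of $\oO(k),\oO(k+1)$ can be prescribed freely. The resulting stability condition is geometric when $\phi_2<\phi_1+1$. For an exceptional triple of bundles on $\bbP^2$, one can prescribe the masses and any phases $\phi_1<\phi_2<\phi_3$ with $\phi_3>\phi_1+1$. In both cases there is a unique stability condition in which the bundles are stable with these data, and it varies continuously. We call these families \emph{chambers}. Line bundles are stable throughout $\uU(\bbP^2)$. See \cite{Oka,Mac} and \cite[Sections 1.3, 2.1]{Li17}.

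\begin{lem}\label{lem:points}
Suppose that all skyscraper sheaves lie in $\pP(\phi)$. Suppose that each is stable, or a nonsplit extension of two stable objects with subobject of class $v_1$ and quotient of class $v_2$. Then nearby stability conditions with $\phi(v_1)<\phi(v_2)$ are geometric.
\end{lem}
\begin{proof}
Semistable objects of bounded mass have finitely many classes. So for a sufficiently close stability condition, a destabilizing sequence of a skyscraper sheaf lies in $\pP(\phi)$. The only candidate is the given extension.
\end{proof}

\subsection{Quantum cohomology and quantum connections}\label{sec:qh}
We work on $\bbC1\oplus\NS(X)_\bbC\oplus\bbC\,\pt$, graded by $\deg=0,1,2$. For a curve class $d$ with $1\le c_1\cdot d\le3$, let $N_d$ be the genus zero invariant with $c_1\cdot d-1$ point insertions. For a divisor $D$,
\[
D\star_\tau a=D\cup a+\sum_d(D\cdot d)N_de^{\tau\cdot d}\,T_d(a).
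\]
Here $T_d$ has degree $1-c_1\cdot d$. It is given by $D'\mapsto(D'\cdot d)d$ if $c_1\cdot d=1$, by $D'\mapsto D'\cdot d$ and $\pt\mapsto d$ if $c_1\cdot d=2$, and by $\pt\mapsto1$ if $c_1\cdot d=3$.

These invariants count simple $J$-holomorphic spheres for a generic almost complex structure $J$ \cite{McS,LT}. We have $N_{e_j}=1$, and classes pulled back from $X_n$ keep their invariants \cite{Hu}. Positivity of intersections and adjunction give
\begin{equation}\label{eq:pos}
N_d\ne0,\ d\notin\{e_1,\dots,e_n\}\quad\Longrightarrow\quad d\cdot e_j\ge0\ \text{ for all }j,\qquad d^2\ge c_1\cdot d-2 .
\end{equation}
The image of such a class on $X_n$ is effective and $K$-negative. So in case (N) only the $e_j$ contribute. In case (R), the contributing classes with $F\cdot d=0$ are $e_j$, $F-e_j$ and $F$, each with $N_d=1$. There are no others if $g\ge1$. A rational surface deforms to a toric one, whose quantum product converges \cite{Iri07}. Hence in all cases $|N_d|\le A^{\omega\cdot d}$ for some $A$. The series therefore converges at $\tau(1)$ for $m\gg0$, and at every $\tau(t)$ because $c_1\cdot d\le3$.

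We view flat sections as covectors by Poincar\'e duality. For $v\in\Lambda(X)_\bbC$, let $y_v$ be the solution of
\begin{equation}\label{eq:qde}
\partial_Dy(a)=-y(D\star_\tau a)
\end{equation}
that is asymptotic, in the large volume limit, to
\[
a\mapsto\frac1{4\pi^2}\int_Xa\,e^{-\tau}\,\widehat\Gamma_X\,(2\pi i)^{\deg}\ch(v),\qquad
\widehat\Gamma_X=\exp\Big(-\gamma c_1+\frac{\pi^2}6\ch_2(T_X)\Big).
\]
At $\tau(1)$ the difference is $O(e^{-cm})$. Up to a constant factor, Iritani's central charge is $Z_\tau(v)=y_v(1)$. It satisfies $Z_\tau(v\otimes L)=Z_{\tau-2\pi iL}(v)$. Its classical part at $\tau=-\omega+2\pi iB$ is
\begin{equation}\label{eq:cl}
Z^{\rm cl}_X=-\int_Xe^{-B-i(\omega+\gamma K_X)/2\pi}\ch+\frac{\ch_2(T_X)}{24}\,r .
\end{equation}
The \emph{truncated equation} of $X\to Y$ with parameters $\psi$ and $z=1$ \cite{HL} is \eqref{eq:qde} along $\tau=-\psi+c_1\log t$, keeping only the contracted classes $d$ with $(c_1-\Ree\psi)\cdot d>0$.

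\subsection{Quasi-convergent paths}
We recall the definitions of \cite{HL,HLJR}. Along a path $\sigma_t$, let $\ell_t(E)=\log m_t(E)+i\pi\phi_t(E)$. Here $m_t$ is the mass, and $\phi_t$ is the mass-weighted average of the Harder--Narasimhan (HN) phases. An object is \emph{limit semistable} if $\phi_t^+-\phi_t^-\to0$. In that case $\ell_t(E)=\log Z_t(E)+o(1)$. The path is \emph{quasi-convergent} if two conditions hold.
\begin{itemize}
\item[(Q1)] Every object has a finite filtration with limit semistable factors $G_k$ such that $\liminf(\phi_t(G_k)-\phi_t(G_{k+1}))>0$.
\item[(Q2)] For limit semistable $E,E'$ and $\ell=\ell_t(E)-\ell_t(E')$, the quotient $\ell/(1+|\ell|)$ converges.
\end{itemize}
Each component of the induced decomposition is generated by a class of limit semistable objects with bounded phase differences.

We measure solutions in the graded gauge used for their asymptotics in \cite{HL}. That is, $\|y\|_t=\sum_at^{-\deg a}|y(a)|$, where $a$ runs over a homogeneous basis. The \emph{growth rate} of $v$ is $\chi(v)=\limsup t^{-1}\log\|y_v\|_t$. The \emph{spanning condition} requires each subspace $\{\chi\le\chi_0\}$ to be spanned by objects $E$ that are semistable for $t\gg0$ and satisfy
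\begin{equation}\label{eq:span}
\liminf|Z_t(E)|/\|y_E\|_t>0 .
\end{equation}

\subsection{Special functions}
Put $q=e^\tau$. For $0<|\Imm\tau|<\pi$ we define
\[
\Xi(\tau)=\frac{ie^{q}}{2\pi}\int_0^\infty\frac{e^{-u}\,du}{u-q},\qquad
\Theta(\tau)=-\int_0^\infty e^{-u}\log\Big(1+\frac uq\Big)\frac{du}u .
\]
The first is the exponential integral $\frac i{2\pi}E_1(-q)$. We have $\Xi'=e^q/2\pi i$ and $\Theta''=q\Theta'-1$. As $\Ree\tau\to\infty$, $\Xi\sim e^q/2\pi iq$ and $\Theta,\Theta'=O(1/q)$. As $\Ree\tau\to-\infty$,
\begin{equation}\label{eq:small}
\Xi=\frac{\tau+\gamma}{2\pi i}-\frac{\operatorname{sgn}\Imm\tau}2+o(1),\qquad
\Theta=-\frac{(\tau+\gamma)^2}2-\frac{\pi^2}4+o(1).
\end{equation}
The second formula is the residue at $s=0$ of the Mellin integrand $-\pi\Gamma(s)e^{-s\tau}/(s\sin\pi s)$.

For $k=1,2$, let $G_k(\tau)=\frac1{2\pi i}\int_{\Ree s=1/2}\Gamma(s)^{k+1}e^{-s\tau}ds$, continued to an entire function. It solves $(-\partial)^{k+1}G_k=qG_k$, and it equals $\int_{\bbR_{>0}^k}\exp(-\lambda(\sum u_j+1/\prod u_j))\prod du_j/u_j$ when $\lambda=e^{\tau/(k+1)}$ has argument in $(-\frac\pi2,\frac\pi2)$. By \cite[Chapter V]{Luk}, there is a constant $c_k>0$ with
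\begin{equation}\label{eq:Gasy}
G_k\sim c_k\lambda^{-k/2}e^{-(k+1)\lambda}\qquad(\Ree\tau\to\infty,\ |\Imm\tau|\le(k+1)\pi).
\end{equation}
Also $G_1=-\tau-2\gamma+o(1)$ as $\Ree\tau\to-\infty$.

\begin{lem}\label{lem:mono}
Fix $\Imm\tau$ and let $\Ree\tau$ increase from $-\infty$ to $\infty$.
\begin{enumerate}
\item If $-\pi<\Imm\tau<0$, then $\arg\Xi$ decreases strictly from $\pi/2$ to $-\infty$, and $\Xi\in(0,\frac12)$ when $\arg\Xi=0$. The other sign is covered by $\Xi(\bar\tau)=-\overline{\Xi(\tau)}$.
\item If $0<\Imm\tau<2\pi$, then $G_1\neq0$ and $\arg G_1$ decreases strictly from $0$ to $-\infty$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The integral $I$ in the definition of $\Xi$ has $\Imm I<0$, and $\Xi'/\Xi=-1/I$. As long as $\arg\Xi=\frac\pi2+\Imm q+\arg I\ge0$, we have $-\frac\pi2<\Imm q<0$. So $\Ree\Xi$ decreases, starting from a value below $\frac12$.

(2) The function $\Imm(G_1'\overline{G_1})$ has derivative $\Imm q\,|G_1|^2$. It tends to $-\Imm\tau$ at $-\infty$, and to $0$ at $+\infty$ if $\Imm\tau<\pi$. In either case it is negative.
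\end{proof}

\section{Gluing stability conditions}

Let $\dD=\langle\dD_1,\dD_2\rangle$. We call $\sigma_1\in\Stab(\dD_1)$ and $\sigma_2\in\Stab(\dD_2)$ \emph{separated} if, for some $a\in\bbR$ and small $\eps>0$,
\[
\Hom\big(\pP_1(>a-\eps),\,\pP_2(\le a+1+\eps)\big)=0 .
\]

\begin{lem}\label{lem:glue}
A separated pair has a unique gluing $\sigma_1*\sigma_2\in\Stab(\dD)$ with $Z=Z_1\oplus Z_2$ and $\pP_i(\phi)\subset\pP(\phi)$. It depends continuously on the pair.
\end{lem}
\begin{proof}
Apart from the support property, this is \cite[Proposition 2.2, Theorems 3.6 and 4.3]{CP}, applied at the phases $a$ and $a+\eps$. Let $E$ be stable of phase $\phi\in(a,a+1]$, with $0\to E_2\to E\to E_1\to0$ and both $E_i\ne0$. Then $E_2\in\pP_2(a,\phi]$ and $E_1\in\pP_1[\phi,a+1]$. Let $Q$ be the last HN factor of $E_2$. If $\phi(Q)\le a+\eps$, then $\Ext^1(E_1,Q)=0$, and $Q$ is a destabilizing quotient of $E$. So all HN factors of $E_1$ and $E_2$ have phases in $(a+\eps,a+1]$. It follows that $|Z(E)|\ge\sin(\pi\eps/2)(m(E_1)+m(E_2))$.
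\end{proof}

Let $f\colon X\to Y$ be the blowup of a point $o$, with exceptional curve $e$, and let $S=\oO_e(-1)$. We have $\Hom(S,f^*E)=\Hom(\oO_o[-1],E)$ and $\Hom(f^*E,\oO_e)=\Hom(E,\oO_o)$. So a pair on $\langle S,\dD^b(Y)\rangle$, respectively on $\langle\dD^b(Y),\oO_e\rangle$, is separated if
\begin{equation}\label{eq:sep}
\phi(S)<\phi^-(\oO_o)-1,\qquad\text{respectively}\qquad\phi(\oO_e)>\phi^+(\oO_o).
\end{equation}

\section{Stability conditions along the steps of the MMP}

\subsection{Blowups}
We keep the notation $f,o,e,S$.

\begin{prop}\label{prop:wall}
Let $Z$ be as in \eqref{eq:Z}, where $\omega$ is the pullback of an ample class on $Y$, $\beta^2<2\alpha\omega^2$, and $Z(S)\in(0,1)$. Then a neighbourhood of $Z$ among the charges $W$ with $W(\pt)=-1$ lifts continuously to $\Stab(X)$, as follows.
\begin{enumerate}
\item If $\Imm W(S)>0$, the lift is geometric.
\item If $\Imm W(S)<0$, it is glued from $W\circ f^*\in\uU(Y)$ in both ways: with $\phi(S)\in(-1,0)$, and with $\phi(\oO_e)\in(1,2)$.
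\end{enumerate}
\end{prop}
\begin{proof}
We first assume that $Z$ is rational.

\emph{Step 1: the heart.} The charge $Z\circ f^*$ has parameters $\alpha+(B\cdot e)^2/2$ and $\beta$, so it lies in $\uU(Y)$. Let $\aA_Y$ be its heart. Let $\aA$ be the heart obtained from $\langle S[1]\rangle$ and $\aA_Y$ by recollement along $f_*$ \cite[1.4.10]{BBD}. The functor $f_*\colon\aA\to\aA_Y$ is exact and kills exactly the sums of copies of $S[1]$. The functor $f^*$ is exact because $\Hom(S[k],f^*\aA_Y)=0$ for $k\ge2$. An ascending chain of subobjects in $\aA$ becomes constant after applying $f_*$. It then stops because $\Hom(S[1],-)$ is finite dimensional. So $\aA$ is Noetherian.

We have $\Imm Z=\Imm(Z\circ f^*)\circ f_*\ge0$ on $\aA$. Consider the counit $f^*f_*E\to E$ and the sequence $0\to S[1]\to f^*\oO_o\to\oO_e\to0$. They show that every object with $\Imm Z=0$ is an iterated extension of the simple objects
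\[
S[1],\qquad\oO_e,\qquad\oO_p\ (p\notin e),\qquad f^*V[1],
\]
where $V$ is a slope stable bundle with $\Imm Z(f^*V)=0$. The charge $Z$ is negative on all of them. Since $\Imm Z$ is discrete, $Z_s=Z+sr$ is a stability function on $\aA$ with the HN property for all $s>-\eps$.

\emph{Step 2: a Bogomolov inequality.} We claim that
\[
Q:=\Delta+A(\Imm Z)^2\ge0
\]
on all $Z_s$-stable objects $E$ with $s\ge0$ and $\Imm Z(E)>0$. Here $A$ depends only on $\omega$ and is locally bounded. By the Hodge index theorem, $Q$ is negative definite on $\ker Z_s$.

We use induction on $\Imm Z(E)$. For each $s>-\eps$, $\Ree Z_s$ is bounded below on subobjects of $E$. Hence the subobjects that destabilize $E$ somewhere on a compact interval of $s$ give finitely many values of $(Z,r)$. So if $E$ does not remain stable as $s$ grows, it becomes strictly semistable. Its stable factors then have $Q\ge0$ by induction, and so does $E$ by \cite[Appendix A]{BMS}.

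Suppose that $E$ is stable for all $s\gg0$. The objects $\oO_p$, $\oO_e$ and $S[1]$ have phase one. By Serre duality, $\Hom^k(E,\oO_p)=0$ for $k\ne0,1$, and $\Hom^k(E,S)=0$ for $k\ne1$. Thus $E$ is a complex of vector bundles in degrees $-1,0$, and
\[
d:=c_1(E)\cdot e=-\chi(E,S)\ge0 .
\]
Moreover $f^*f_*E\subset E$. So every nonzero $E_1\subset f_*E$ has $\Imm Z(E_1)>0$ and $r(E_1)\Imm Z(E)\ge r(E)\Imm Z(E_1)$.

If $r(E)=0$, it follows that $f_*E$ and $E$ are torsion sheaves. Write $c_1(E)=D+ae$, where $a\ge0$ and $D$ is effective and does not contain $e$. Then $a\le D\cdot e$ because $d\ge0$. Both the class of $f_*D$ and its multiplicity $D\cdot e$ at $o$ are $O(\omega\cdot D)$. This gives $Q(E)\ge0$ for a suitable $A$.

If $r(E)>0$, then $f_*E$ is a slope semistable torsion-free sheaf, and we put $E'=E$. If $r(E)<0$, then $\hH^0(f_*E)$ has dimension zero and $\hH^{-1}(f_*E)$ is slope semistable, and we put $E'=E^\vee[1]$. In both cases $E'$ is a sheaf with $c_1(E')\cdot e=d$ and $\Hom(\oO_e,E')=0$. Its torsion $T$ is supported on $e$, so $T$ is an extension of sheaves $\oO_e(k)$ with $k<0$. Hence $c_1(T)=ae$ with $a\geq 0$, and $\ch_2(T)\le0$. The sheaf $E'/T$ is slope semistable for the nef and big class $\omega$, so $\Delta(E'/T)\ge0$ \cite[Theorem 7.3.3]{HuL}. The claim follows from
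\[
\Delta(E)=\Delta(E'/T)+2ad+a^2-2|r(E)|\ch_2(T)\ge0 .
\]

\emph{Step 3: deformation.} Every stable object of $\aA$ other than $S[1]$ and $\oO_e$ now has $Q\ge0$. So $(Z,\aA)$ satisfies the support property, with a constant that is locally bounded on the wall. By (S1) it extends over a ball of locally uniform radius. Such balls also cover the irrational points, so it suffices to identify the lift on each half-ball. By uniqueness of lifts, this can be checked near the centre.

For $\Imm W(S)>0$, apply Lemma \ref{lem:points} to the sequences $0\to\oO_e\to\oO_p\to S[1]\to0$. For $\Imm W(S)<0$, take $W\circ f^*=Z\circ f^*$. The gluing with $\phi(\oO_e)\in(1,2)$ has heart generated by $f^*\aA_Y$ and $\oO_e[-1]$. This heart lies in $\pP_{(Z,\aA)}[0,1]$, so the gluing equals the lift by (S2). In this heart there is a nonsplit sequence $0\to\oO_e[-1]\to S[1]\to f^*\oO_o\to0$ with simple outer terms. Hence $S$ is stable of phase in $(-1,0)$, and the lift also equals the other gluing.
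\end{proof}

\subsection{Ruled surfaces}\label{sec:ruled}
Let $p\colon Y\to C$ be a $\bbP^1$-bundle. Let $M_1,M_2$ be line bundles of fibre degrees $k,k+1$, and put $\dD_a=M_a\otimes p^*\dD^b(C)$. Then $\dD^b(Y)=\langle\dD_1,\dD_2\rangle$. Given $w_a\in\bbC$ and $\kappa_a$ with $\Imm\kappa_a>0$, put $z_a=e^{w_a}$, $\phi_a=\Imm w_a/\pi$, and
\begin{equation}\label{eq:ruled}
Z(M_a\otimes p^*E)=z_a\big(\deg E-\kappa_a\,r(E)\big).
\end{equation}
Slope stability gives $\sigma_a\in\Stab(\dD_a)$ with this charge, in which points of $C$ have phase $\phi_a$. If $\kappa_a=\kappa-M_a\cdot h$, then
\begin{equation}\label{eq:prod}
Z=(z_2-z_1)\int e^{-\zeta h-\kappa F}\ch,\qquad\zeta=k+\frac{z_1}{z_1-z_2},
\end{equation}
and $\Imm\zeta>0$ for $0<\phi_2-\phi_1<1$.

\begin{prop}\label{prop:ruled}
Fix $A,\delta>0$, and suppose that $|\kappa_a-\kappa|\le A$.
\begin{enumerate}
\item If $\phi_2-\phi_1\ge1+\delta$ and $\Imm\kappa$ is large in terms of $A$ and $\delta$, then $\sigma_1$ and $\sigma_2$ are separated.
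\item Fix a compact path $(w_1,w_2)$ on which $\phi_2-\phi_1$ increases strictly from a value in $(0,1)$ to a value $>1$. Let $\Imm\kappa\gg0$. Then every path \eqref{eq:ruled} whose $w_a$ are close enough to the fixed ones lifts to $\Stab(Y)$, starting in $\bbC^*\uU(Y)$ and ending at $\sigma_1*\sigma_2$.
\end{enumerate}
\end{prop}
\begin{proof}
There is a constant $A_0$ with the following property: if $E_1,E_2$ are semistable bundles and $\Hom(M_1\otimes p^*E_1,M_2\otimes p^*E_2)\ne0$, then $\mu(E_1)\le\mu(E_2)+A_0$. A bounded change of slope or of $\kappa_a$ changes phases by $O(1/\Imm\kappa)$. This proves (1).

Where $\phi_2-\phi_1\le1-\delta$, the charge is \eqref{eq:prod} up to a bounded change of $\kappa$ and a bounded multiple of $r$. So it lies in $\bbC^*\uU(Y)$. It remains to cross $\phi_2-\phi_1=1$.

At the crossing values of $w_a$, choose $\kappa_2=\kappa$ and $\kappa_1=\kappa+A_0+2$. This pair is separated at $a=\phi_1-\frac12$, and it stays separated when $\phi_2$ increases. Call its gluing $\sigma^0$. The heart $\pP^0(\phi_1,\phi_2]$ consists of extensions
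\[
0\to M_2\otimes p^*E_2\to E\to M_1\otimes p^*E_1[1]\to0
\]
with $E_1,E_2$ sheaves. Let $E$ be stable of phase $<\phi_2$. The slopes of $E_1$ exceed those of $E_2$ by at least $A_0+2$. So the extension splits, and one $E_a$ vanishes. If instead $E$ has phase $\phi_2$, both $E_a$ are torsion. Thus (S1) applies with the norm
\[
\|v_1+v_2\|^2=|Z^0(v_1)|^2+|Z^0(v_2)|^2,\qquad v_a\in\Lambda(\dD_a).
\]
The resulting ball contains all parameters with $w_a$ in a fixed small disc and $|\kappa_a-\kappa|\le A+A_0+2$. Choose $\delta$ small compared with this disc. On the part with $\phi_2-\phi_1\ge1+\delta$ the lift is the gluing, since that part is joined to $\sigma^0$ through separated pairs.

The part with $\phi_2-\phi_1<1$ is convex, and it contains geometric points by Lemma \ref{lem:points}. There, a Jordan--H\"older factor of a semistable skyscraper sheaf has bounded norm. As $\Imm\kappa\gg0$, both of its components have rank zero over $C$. Since $z_1,z_2$ are independent over $\bbR$, its class is proportional to the primitive class $\pt$. So skyscraper sheaves meet no wall, and the whole part is geometric.
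\end{proof}

\subsection{The projective plane}
Write $G=G_2$. Up to the factor $4\pi^2$, the quantum central charge of $\bbP^2$ is given by $Z_\tau(\oO(k))=z_k(\tau):=G(\tau-2\pi ik)$.

\begin{prop}\label{prop:plane}
Fix $\Imm\tau\notin\frac\pi2\bbZ$. As $\Ree\tau$ runs through $\bbR$, the path $Z_\tau$ lifts to $\Stab(\bbP^2)$. It starts in $\bbC^*\uU(\bbP^2)$ and ends in the chamber of an exceptional triple $(E_1,E_2,E_3)$. Moreover $Z_\tau(E_k)\sim\pm c_2\lambda_k^{-1}e^{-3\lambda_k}$, where the $\lambda_k$ are the cube roots of $e^\tau$ in order of decreasing imaginary part.
\end{prop}
\begin{proof}
By twisting and dualizing, it suffices to lift the strip $0\le\Imm\tau\le\pi$. Let $T=T_{\bbP^2}(-1)$, with charge $z_T=3z_0-z_{-1}$, and let $\zeta=z_{-1}/z_0$.

\emph{Step 1: $\zeta$ omits $[0,3]$ on the boundary lines.} Summing residues gives
\[
G(\tau)=\sum_{d\ge0}\frac{(-e^\tau)^d}{d!^3}\Big(\frac12\Big(-\tau-3\gamma+3\sum_{j=1}^d\frac1j\Big)^2+b_d\Big),\qquad b_d\in\bbR,\quad b_0=\frac{\pi^2}4 .
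\]
In particular $Z(\pt)=-4\pi^2\sum(-e^\tau)^d/d!^3$. Let $x=\Ree\tau$ and, in this proof, $q=e^x$. The two integral formulas for $G$ give
\[
0<G(x)\le\tfrac12\sqrt{\pi/q},\qquad|G(x\pm\pi i)|\le G(x-\log8)\le\sqrt{2\pi/q}.
\]
Wronskians of the $z_k$ solve $f'''=e^\tau f$, and solutions are determined by their polynomial asymptotics at $-\infty$. Comparing these, with $J(x)=z_T(x+\pi i)$, we get
\begin{equation}\label{eq:wr}
z_1'z_0-z_0'z_1=2\pi i\,G(\tau-\pi i),\qquad\Imm(z_1'\bar z_1)(x)=\pi J(x).
\end{equation}
Here $J'''=qJ$ and $J-(x+3\gamma)^2\to7\pi^2/2$ at $-\infty$. Iterating the integral equation gives $J\ge7\pi^2/2$.

On $\Imm\tau=0$ we have $z_{-1}=\bar z_1$, and $\theta=\arg z_1$ increases from $0$. For $q\le\frac1{20}$ the series gives $\Imm z_1>0$. For $q\le1$ it gives $-Z(\pt)\ge4\pi^2\max(1-q,\,0.12)$. Hence $\Ree z_1=z_0+Z(\pt)/2<0$ for $\frac1{20}\le q\le1$. For $q\ge1$, the inequality $\theta'\le|(\log z_1/z_0)'|$ and \eqref{eq:wr} give $|\zeta|\ge J/(2|G(x-\pi i)|)>3$.

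On $\Imm\tau=\pi$ we have $z_1=\bar z_0$, $Z(\pt)<0$ and $\zeta=3-J/z_0$. By \eqref{eq:wr}, $\arg z_0$ decreases from $0$. For $q\le\frac1{20}$ the series gives $\Imm z_0<0$. For $q\ge\frac1{20}$ we have $3|z_0|\le3\sqrt{40\pi}<J$.

\emph{Step 2: $\zeta$ omits $[0,3]$ on the strip.} The function $G(\log q)$ is the density of a product of three exponential random variables. Such a density is hyperbolically completely monotone, so it has no zeros on $\bbC\setminus\bbR_{\le0}$ \cite[Chapter 5]{Bon}. Thus $G\ne0$ for $|\Imm\tau|\le\pi$.

Continue $\arg G$ from $-\infty$ along a horizontal line without zeros. At $+\infty$ it differs from the value given by \eqref{eq:Gasy} by $\pm2\pi$ times the number of zeros between that line and $\bbR$. Since $\theta'>0$, the quotient $G(x-\pi i)/(G(x)G(x-2\pi i))$ has positive real part. So there are no zeros in $\pi\le|\Imm\tau|\le2\pi$ either.

Thus $\zeta$ is holomorphic on the strip. At the left end it tends to $1$ from the lower half-plane, and at the right end it tends to $\infty$. Continue $\arg(\zeta-3)$ from the left end, where it is close to $-\pi$, to the upper right corner of a long rectangle. Along the top we get $-\pi-\arg z_0$. Along the bottom and the right side we get $\arg z_{-1}-\arg z_0+o(1)$, where $\arg z_{-1}=-\pi+o(1)$ by \eqref{eq:Gasy}. So $\zeta$ has winding number zero about $[0,3]$, and the argument principle applies.

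\emph{Step 3: the phases.} We now have harmonic phases $\phi_{-1},\phi_0,\phi_1,\phi_T$ on the strip, all tending to $0$ at the left end. With the principal argument,
\[
\phi_T=\phi_{-1}+1+\tfrac1\pi\arg(1-3/\zeta).
\]
It follows that $\phi_{-1}\ge\phi_0$ implies $\phi_T\ge\phi_0+1$.

The differences $\phi_1-\phi_0$ and $\phi_1-\phi_T$ tend to $\infty$ at the right end, and they are positive on both boundary lines. The only case to check is $\phi_1-\phi_T$ on $\bbR$. If $\theta\ge\pi$, use $\phi_T<2-\theta/\pi$. If $\theta<\pi$, use $z_T-z_1=3z_0-2\Ree z_1>0$. By the maximum principle both differences are positive on the strip.

\emph{Step 4: the lift.} Where $\phi_{-1}\ge\phi_0$, we use the chamber of $(\oO,T,\oO(1))$. Where $\phi_{-1}<\phi_0$ and $\phi_1>\phi_{-1}+1$, we use the chamber of $(\oO(-1),\oO,\oO(1))$. The two lifts agree just beyond $\phi_{-1}=\phi_0$. Indeed, in the first chamber the universal extension $T\to\oO(-1)[1]\to\oO[1]^{\oplus3}$ is stable when $\phi_T$ is slightly less than $\phi_0+1$.

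There remains the closed set $D=\{\phi_{-1}<\phi_0<\phi_1\le\phi_{-1}+1\}$, on which $\Ree\tau$ is bounded above. A charge lies in $\bbC^*\uU(\bbP^2)$ exactly when the polynomial $k\mapsto Z(e^{kl})$ has two roots in the upper half-plane. This holds for $\Ree\tau\ll0$. By Step 1 it holds on the boundary lines within $D$, where \eqref{eq:Z} has $\beta=0$ and $\alpha,\omega>0$. It also holds where $\phi_1=\phi_{-1}+1$. There we may rotate so that $z_{-1}>0>z_1$ and $\Imm z_0>0$, and the roots solve
\[
2z_0=z_{-1}+z_1-\frac{z_{-1}}{k+1}+\frac{z_1}{k-1}.
\]
The imaginary part of the right side has the sign of $\Imm k$.

Since $z_0\ne0$, the maximum of $\Imm(1/k)$ over the two roots is a subharmonic function of $\tau$. It is therefore negative on all of $D$. On $D$ we use the geometric lift in which $\oO$ has phase $\phi_0$. By (S5), it agrees with the second chamber just beyond $\phi_1=\phi_{-1}+1$. The last assertion follows from \eqref{eq:Gasy}.
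\end{proof}

\subsection{Minimal surfaces}\label{sec:nef}
Let $\sigma$ lift a charge \eqref{eq:Z} in $\uU(Y)$. Fix $\theta\in(0,1)$ and put
\[
\lambda=\cot\pi\theta,\qquad B'=B-\lambda\omega,\qquad\alpha'=\alpha+\lambda\beta+\lambda^2\omega^2/2 .
\]
Then $W:=\lambda\Imm Z-\Ree Z=\ch_2^{B'}-\alpha'r$. For an ample class $H$, put $\mu_H=H\cdot\ch_1^{B'}/r$ and $b_H=\sqrt{2\alpha'H^2}$.

\begin{lem}\label{lem:red}
Let $H$ be any ample class and let $|b|<b_H$.
\begin{enumerate}
\item A torsion-free sheaf with $\mu_H^+\le b$ lies in $\pP(\le\theta)$.
\item Let $E$ be a sheaf with $\mu_H^-(E)>b$ and $H\cdot\ch_1^{B'}(E)-b\,r(E)<b+b_H$. Then the part $E_{>\theta}$ of its HN filtration is a subsheaf with $\mu_H^->b$, and $W(E_{>\theta})\ge W(E)$. If it is nonzero, then $W(E_{>\theta})>0$.
\end{enumerate}
\end{lem}
\begin{proof}
The charges $-W+i(H\cdot\ch_1^{B'}-br)$ form a connected family in $\uU(Y)$ with constant real part. The family contains $-W+i\Imm Z$, which is obtained from $Z$ by a shear taking the phase $\theta$ to $\frac12$. By (S3), $\pP(>\theta)$ equals $\pP_{H,b}(>\frac12)$ for every member. This gives (1).

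In (2), the sequence $E_{>\theta}\to E\to Q$ is exact in the tilted heart of $(H,b')$ for every $b'\in(-b_H,b]$. So the sheaf $\hH^{-1}(Q)$ has $\mu_H^+\le-b_H$. If it were nonzero, it would contribute at least $b+b_H$ to the imaginary part of the charge of $E$ at $(H,b)$. Hence it vanishes, and the assertions follow.
\end{proof}

\begin{prop}\label{prop:nef}
Let $K\not\equiv0$ be a nef integral class on a surface $Y$. Let $\omega_x=\omega_0+xK$ with $\omega_0$ ample, and let $Z_x=-\int e^{-B-i\omega_x}\ch+\,a_xr$ with $a_x$ bounded. Then the geometric lift of $Z_x$, $x\gg0$, satisfies \textup{(Q1)}. The objects that are semistable for $x\gg0$ span $\Lambda(Y)_\bbC$.
\end{prop}
\begin{proof}
Call a torsion sheaf \emph{vertical} if $K\cdot c_1=0$. Its charge does not depend on $x$. For a torsion-free sheaf $V$, put $\delta(V)=K\cdot\ch_1^B(V)/r(V)$. The phase of $Z_x(V)$ has a limit $\vartheta(V)$. If $K^2>0$, it is $0$. If $K^2=0$, it is $\frac1\pi\arctan(\delta(V)/a)$, where $a=K\cdot\omega_0$. In that case $\alpha'=(1+\lambda^2)ax+O(1)$.

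\emph{Step 1: torsion sheaves.} Apply Lemma \ref{lem:red}(2) with $H=\omega_x$ and $b=0$. For large $x$, every torsion sheaf with $\omega_x\cdot c_1\le\omega_x^2/2$ has the same HN filtration for $\sigma_x$ as in the category of torsion sheaves. This applies to vertical sheaves of bounded degree. If $K^2>0$, it applies to any fixed torsion sheaf.

\emph{Step 2: upper bounds.} Let $V$ be torsion-free, and let $\theta\in(0,\frac12)$ exceed $\vartheta$ on all its subsheaves. We claim that $\phi_x^+(V)\le\theta$ for $x\gg0$. By Lemma \ref{lem:red}(1), it suffices to find $H$ with $\mu_H^+(V)<b_H$. If $K^2>0$, take $H=\omega_x$. Then $\mu_H^+\sim\lambda\omega_x^2$ and $b_H\sim\sqrt{1+\lambda^2}\,\omega_x^2$. If $K^2=0$, take $H=\omega_0/\lambda+\lambda\omega_x$. Let $\delta^+$ be the maximum of $\delta$ on subsheaves, so that $\lambda\delta^+<a$. Then
\[
\mu_H^+(V)\le(\lambda\delta^++a+2\lambda^2a)x+O(1),\qquad b_H=2a(1+\lambda^2)x+O(1).
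\]

Derived duality sends $(B,a_x,\phi)$ to $(-B,\bar a_x,-\phi)$. So every vector bundle has $\liminf\phi_x^-\ge-\frac12$, and by resolution so does every sheaf. For $0<\theta\le\frac12$, the class $\tT_\theta$ of sheaves with $\liminf\phi^-_x\ge\theta$ is therefore closed under quotients and extensions.

\emph{Step 3: lower bounds.} Let $K^2=0$, and let $V$ be torsion-free and $\delta$-semistable with $\delta=\delta(V)>0$. We claim that $V$ has a subsheaf $V'\in\tT_{\vartheta(V)}$ with vertical quotient.

Take $\theta<\vartheta(V)$ close to $\vartheta(V)$, so that $\lambda\delta-a$ is small and positive. Put $H=(\delta/a)\omega_0+\lambda\omega_x$. With errors uniform in $\theta$,
\[
\mu_H^\pm(V)=H^2+O(1),\qquad W(V)=r(V)(H^2/2-\alpha')+O(1),\qquad H^2/2-\alpha'=(\lambda\delta-a)x+O(1).
\]
Lemma \ref{lem:red}(2) applies with $b=b_H-1$, so $U=V_{>\theta}$ is a subsheaf. A $\mu_H$-HN factor of $U$ has slope $\mu\in(0,H^2+O(1)]$. By the Bogomolov and Hodge inequalities, it has $\ch_2^{B'}/r\le\mu^2/2H^2\le\mu/2+O(1)$. Therefore
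\[
W(V)\le W(U)\le r(U)(H^2/2-\alpha')+\tfrac12\big(H\cdot\ch_1^{B'}(U)-r(U)H^2\big)+O(1).
\]
For $x\gg0$ this forces $r(U)=r(V)$ and $H\cdot c_1(V/U)=O(1)$. So $V/U$ is vertical, of degree bounded independently of $\theta$ and $x$.

By Step 1, every vertical quotient of $V$ with phases $<\vartheta(V)$ is a quotient of some such $V/U$. Choose one of maximal degree and let $V'$ be the kernel. Then $V'$ has no nonzero quotient of this kind. The same argument applied to $V'$ gives $V'_{>\theta}=V'$ for $x\gg0$, which proves the claim.

We deduce that a line bundle $E$ on an integral curve of positive $K$-degree lies in $\tT_{1/2}$. For $K^2>0$ this is Step 1. For $K^2=0$, take a line bundle $L$ with $\delta(L)\gg0$. For $k\gg0$ there is a nonzero map $L(-kK)\to E$. The image of the subsheaf given by the claim has finite colength. So $E\in\tT_{\vartheta(L)}$, and $\vartheta(L)$ can be taken arbitrarily close to $\frac12$.

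\emph{Step 4: filtrations.} Divide a given sheaf by its largest subsheaf in $\tT_{1/2}$. The quotient $E$ has vertical torsion. Let $\theta_1$ be the maximum of the phases of its torsion subsheaves and of the values of $\vartheta$ on subsheaves of $E/E_{\rm tors}$. By Steps 1 and 2, $\limsup\phi_x^+(E)\le\max(\theta_1,0)$.

If $\theta_1>0$, then $E$ has a nonzero subsheaf in $\tT_{\theta_1}$, by Step 1 or Step 3. Here we use the Artin--Rees lemma: a subsheaf of $E/E_{\rm tors}$ lifts to $E$ after it is shrunk along the support of $E_{\rm tors}$. The largest subsheaf of $E$ in $\tT_{\theta_1}$ is limit semistable of phase $\theta_1$. Divide by it and repeat. The phases decrease strictly. The process stops, because the pair (rank, degree of the torsion) decreases lexicographically.

Now apply this to $\hH^0$ of a complex. We obtain a filtration whose first factor has $\liminf\phi_x^-\ge\frac12$, whose last factor has $\limsup\phi_x^+\le0$, and whose other factors are limit semistable. So for $\theta\in(0,\frac12)$ outside a finite set, the truncation at $\theta$ is eventually independent of $x$, and it is locally constant in $\theta$. Duality and shifts give the same on every interval $(\frac k2,\frac{k+1}2)$. These truncations form the filtration required by (Q1).

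Finally, let $L$ be a line bundle with $L-B$ ample. For $x\gg0$, the phase $\theta$ of $Z_x(L)$ lies in $(0,\frac12)$. The class $H=L-B'$ is ample, $W(L)=0$, and $b_H=H^2=\mu_H(L)$. Apply Lemma \ref{lem:red}(2) with $b$ close to $b_H$. If $L_{>\theta}\ne0$, it has finite colength in $L$, which contradicts $W(L_{>\theta})>0$. So $L$ is semistable. These line bundles span $\Lambda(Y)_\bbC$.
\end{proof}

\section{Solutions of the quantum differential equation}

We return to the setting of Theorem \ref{thm:main}. After twisting we may assume that all $k_j=0$. Put $\tau_j=\tau\cdot e_j$ and $q_j=e^{\tau_j}$. Along the path, $|q_j|=e^{x-ms_j}$. Let $\Lambda_i\subset\Lambda(X)_\bbC$ be the pullback of $\Lambda(X_i)_\bbC$. We write classes as $v=v'+\sum a_jS_j$ with $v'\in\Lambda_n$.

\subsection{Explicit solutions}
The \emph{model equation} is \eqref{eq:qde} with only the classes $e_j$ kept. In it $y(\pt)$ is constant, $\partial_{\tau_j}y(1)=y(e_j)$, and $\partial_{\tau_j}y(e_j)=q_jy(e_j)-y(\pt)$. A blowup lowers $\ch_2(T_X)$ by $\frac32$. Also $\ch(S_j)=e_j\mp\frac12\pt$, with the upper sign for left $j$. So \eqref{eq:small} identifies the solution with the asymptotics of Section \ref{sec:qh}:
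\begin{equation}\label{eq:model}
Z^0(v)=Z^{\rm cl}_{X_n}(v')+\sum_j\Big(\frac{r(v)}{4\pi^2}\Theta(\tau_j)+a_j\,\Xi(\tau_j)\Big),\qquad
y^0_v(e_j)=\frac{r(v)}{4\pi^2}\Theta'(\tau_j)+\frac{a_je^{q_j}}{2\pi i}.
\end{equation}
In case (N) we have $Z=Z^0$. For the rest of this section we assume (P) or (R), and we put $\rho=e^{x-ms_*}$.

The \emph{base equation} is \eqref{eq:qde} on $X_n$ with only the class $l$ or $F$ kept. Call its central charge $Z^{\rm b}$. In case (P) it is the charge of Proposition \ref{prop:plane}. In case (R), put $\tau_F=\tau\cdot F$ and $\tau_h=\tau\cdot h$, and take $k=\lfloor B\cdot F\rfloor$ in Section \ref{sec:ruled}. Then $Z^{\rm b}$ is \eqref{eq:prod} with
\begin{equation}\label{eq:base}
z_a=\frac i{2\pi}G_1(\tau_F-2\pi iM_a\cdot F),\qquad\kappa=\frac i{2\pi}\big(-\tau_h-(2-2g)\gamma\big).
\end{equation}
We put $\lambda_a=\exp(\tau_F/2-\pi iM_a\cdot F)$, so that $|\lambda_a|=\rho$ and $\lambda_2=-\lambda_1$.

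\begin{lem}\label{lem:conic}
In case \textup{(R)}, keep in \eqref{eq:qde} all classes with $F\cdot d=0$. For $m\gg0$ and $\rho\ge\sqrt m$, the resulting central charge on $\Lambda_n$ is \eqref{eq:ruled}, with $z_a$ as in \eqref{eq:base} and $\kappa_a=\kappa-M_a\cdot h+\eps_a(x)$. The error $\eps_a(x)$ is $O(e^{-cm})$ uniformly in $x$, and it converges as $x\to\infty$.
\end{lem}
\begin{proof}
Put $q_F=e^{\tau_F}$. From $h\star h=q_F+\sum(q_F/q_j)(F-e_j)$ we get
\[
\partial_{\tau_F}^2Z=q_FZ-\sum_j\frac{q_F}{q_j}(\partial_{\tau_h}+\partial_{\tau_j})Z .
\]
This determines $Z$, as a series in $q_F$ with coefficients polynomial in $\tau_F$, from its leading term $Z^0$. Consider
\[
\int_0^\infty e^{-u-q_F/u}\Big(-\tau_h-(2-2g)\gamma-\sum_j\log(1+u/q_j)\Big)\frac{du}u .
\]
Integration by parts shows that it solves the same equation. It is a series of the same form, since its monodromy in $q_F$ adds the integral over a small circle. Its leading term is $4\pi^2Z^0(\oO_X)$. So it equals $4\pi^2Z(\oO_X)$, and the other line bundles on $X_n$ are obtained by translating $\tau$.

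For $|\Imm\tau_F|<2\pi$, deform the contour to the path of steepest descent through $u=e^{\tau_F/2}$. This path stays within $3\rho$ of $\bbR_{\ge0}$, and $\rho=O(e^{-cm}|\Imm q_j|)$. So it avoids the cuts of the logarithms, and $\log(1+u/q_j)=O(|u/q_j|)$ on it. Laplace's method gives the bound on $\eps_a$, and shows that $\eps_a\to\frac1{2\pi i}\sum\log(1+\lambda_a/q_j)$. The ratios $\lambda_a/q_j$ do not depend on $x$.
\end{proof}

\subsection{Separation of scales}
We use a standard cone lemma.

\begin{lem}\label{lem:cone}
Consider $y'=(e^xD+P(x))y$ on $[x_0,\infty)$, with $D$ constant and diagonal. Write $y=(y^+,y^-)$. Suppose that the real parts of the entries of $D$ on $y^+$ exceed those on $y^-$ by at least $b>0$, and that $\|P\|\le\delta be^x$ with $\delta\le\frac1{20}$.
\begin{enumerate}
\item For $4\delta\le\eps\le1/(4\delta)$, the inequality $|y^-|\le\eps|y^+|$ persists as $x$ increases.
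\item The solutions with $|y^+|\le4\delta|y^-|$ for all $x$ form a subspace $V$ of dimension $\dim y^-$.
\item Growth rates on $V$ lie below the middle of the gap, and those outside $V$ lie above it, in each case by at least $b/4$.
\end{enumerate}
\end{lem}
\begin{proof}
The ratio $u=|y^-|/|y^+|$ satisfies $(\log u)'\le be^x(-1+\delta(2+u+1/u))$. This is at most $-be^x/2$ for $4\delta\le u\le1/(4\delta)$. This proves (1), and it shows that solutions outside $V$ eventually have $u\le4\delta$. Differentiating $\log|y^\pm|$ now gives (3), so $V$ is a subspace. It injects into the values $y^-(x_0)$. It also contains any limit of the subspaces $\{y^+(x_k)=0\}$ with $x_k\to\infty$.
\end{proof}

The operator $\omega\star$ has norm $O(t)$ for $\|\cdot\|_t$, locally uniformly in $m$. By \eqref{eq:qde}, $\chi(v)$ is therefore continuous in $m$. By (3), \emph{the subspaces $V\subset\Lambda(X)_\bbC$ that occur below do not depend on $m\gg0$.}

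Define $x_i$ by $|q_i(x_i)|=\sqrt m$ for $1\le i\le n$. Put $x_{n+1}=m(s_n+s_*)/2$, and define $x_*$ by $\rho(x_*)=\sqrt m$. If $g=0$, let $L_{a,1}$ and $L_{a,2}=L_{a,1}(F)$ be the line bundles in $\dD_a$ with $0<(B-L_{a,1})\cdot h<1$. In the next statement and its proof, $o(\cdot)$ refers to $m\to\infty$ and is uniform in $x$, except in part (5).

\begin{prop}\label{prop:ode}
The following hold for $m\gg0$.
\begin{enumerate}
\item On $\Lambda_{i-1}$ and for $0\le x\le x_i$, we have $Z=Z^0+O(e^{-cm})$. On $\Lambda_n$ and for $0\le x\le x_*$, we have $Z=Z^{\rm b}+\frac r{4\pi^2}\sum\Theta(\tau_j)+O(e^{-cm})$.
\item For $x\ge x_i$, we have $Z(S_i)\ne0$ and $(\log Z(S_i))'=q_i(1+o(1))$.
\item In case \textup{(P)} and for $x\ge x_*$, we have $Z(E_k)\neq0$ and $(\log Z(E_k))'=-3\lambda_k(1+o(1))$.
\item In case \textup{(R)} with $g=0$ and for $x\ge x_*$, the charges $Z(L_{a,b})$ are nonzero, with phases $\phi_a+o(\rho)$. The difference $\phi(L_{a,2})-\phi(L_{a,1})$ is positive and grows linearly in $t$.
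\item Let $m$ be fixed. The growth rate is constant on the nonzero classes of each component in Theorem \textup{\ref{thm:main}(3)}, and different components have different growth rates. Each exceptional generator satisfies \eqref{eq:span}, and has $\log Z=-ut+o(t)$ for some constant $u$. If $g\ge1$, then \eqref{eq:span} holds for the nonzero sheaves in $\dD_a$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 0: the size of the coefficients.} The class $P=\omega_n+s_*K_{X_n}$ is zero in case (P), and equals $pF$ with $p>0$ in case (R). We have $|e^{\tau\cdot d}|=\rho^{c_1\cdot d}e^{-m\,c(d)}$, where
\[
c(d)=(\omega+s_*K_X)\cdot d=P\cdot d+\sum_j(s_*-s_j)\,d\cdot e_j .
\]
Let $d$ be a contributing class other than the $e_j$. By \eqref{eq:pos}, $c(d)\ge0$, with equality only for $d=l$ or $d=F$. Also $c(d)\ge\omega\cdot d-3s_*$. So any sum over such classes has the order of its terms with smallest $c(d)$, for each value of $c_1\cdot d$.

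Put $R=\max(1,\rho)$. We use the basis consisting of $1$, $\pt$, the $e_j$, and either $l$ or $h,F$. Define
\[
\hat y(a)=y(a)/(R^{\deg a}\eta^{\nu(a)}).
\]
In Steps 1 and 2, and throughout case (P), we take $\eta=1$. In case (R), from Step 3 on, we take $\eta=\max(1/R,\eta_0)$ with $\eta_0=e^{-mp/2}$, and
\[
\nu(1)=\nu(h)=0,\qquad\nu(e_j)=\tfrac12,\qquad\nu(F)=\nu(\pt)=1 .
\]
The cup product and the classes with $F\cdot d=0$ do not lower $\nu$. All other classes carry a factor $\eta_0^2$. So for either choice of $\eta$,
\begin{equation}\label{eq:sys}
\hat y'=\big(\diag(q_1,\dots,q_n,0,\dots,0)+O(R)\big)\hat y ,
\end{equation}
where $q_j$ acts on $\hat y(e_j)$. The ratios $|q_{j+1}/q_j|$ and $\rho/|q_n|$ are $O(e^{-cm})$.

\emph{Step 1: comparison with the model.} Call $j$ \emph{dominant} if $\Ree q_j>0$, and \emph{recessive} otherwise. For dominant $i$, let $y^+$ consist of the $\hat y(e_j)$ with $j\le i$ dominant. For recessive $i$, let $y^-$ consist of those with $j\le i$ recessive. Lemma \ref{lem:cone} applies on $[x_i,\infty)$ with $\delta=O(m^{-1/2})$, and on $[x_{i+1},\infty)$ with $\delta=O(e^{-cm})$. It gives a subspace $V_i$.

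By \eqref{eq:model}, the corresponding subspace $V_i^0$ of the model is as follows. For dominant $i$, it is defined by $a_j=0$ for all dominant $j\le i$. For recessive $i$, it is spanned by the $S_j$ with $j\le i$ recessive. We show by induction that $V_i=V_i^0$, and that for $i\le n+1$
\begin{equation}\label{eq:comp}
y_v=y_v^0+O(e^{-cm})\ \text{ on }[0,x_i],\quad\text{if }a_j(v)=0\text{ for all dominant }j<i .
\end{equation}

Let $N$ be the maximum of $|y_v|+|y_v^0|$ on $[0,x_i]$. The difference $y_v-y_v^0$ solves the model equation with a forcing term $O(e^{-cm}N)$, and it is $O(e^{-cm})$ at $x=0$. For dominant $j<i$ we have $v\in V_j=V_j^0$. So the $e_j$-coordinate of the difference is $O(e^{-cm}N)$ at $x_i$. The model is triangular, and we solve it in the order $\pt$, divisors, $1$. We integrate the coordinates just mentioned backwards from $x_i$, and all others forwards from $0$. Every propagator used is at most $e^{O(\sqrt m)}$, and so is $|y_v^0|$. Thus $|y_v-y_v^0|=O(e^{-cm}(1+N))$, which gives \eqref{eq:comp}.

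Now let $v\in V_i$. By growth rates, $v\in V_j$ for all dominant $j<i$, so \eqref{eq:comp} applies. Suppose that $v\notin V_i^0$. If $i$ is dominant, then $|y_v^0(e_i)|\ge e^{c\sqrt m}$ at $x_i$, and this coordinate dominates all the others. If $i$ is recessive, then $y^-(x_i)\to0$ as $m\to\infty$. But the first nonzero item among $r(v)$, $c_1(v')$, $(a_j)_{j>i}$, $\ch_2(v')$ keeps a coordinate of $y^+(x_i)$ away from zero. Both cases contradict Lemma \ref{lem:cone}(2). So $V_i\subset V_i^0$, and the dimensions agree. This proves the first half of (1).

\emph{Step 2: the objects $S_i$.} For $v=S_i$, all other coordinates are $o(|\hat y(e_i)|)$ at $x_i$, by \eqref{eq:model} and \eqref{eq:comp}. This persists for $x\ge x_i$. For the faster growing coordinates use Lemma \ref{lem:cone}(2), and for the remaining ones use Lemma \ref{lem:cone}(1). Hence
\[
y(e_i)'=q_i(1+o(1))\,y(e_i),\qquad Z'=-y(c_1)=(1+o(1))\,y(e_i).
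\]
So $u=q_iZ/y(e_i)$ satisfies $u'=q_i\big(1-u+o(1)(1+|u|)\big)$, and $u(x_i)=1+o(1)$. If $i$ is dominant, $u$ stays within $o(1)$ of $1$. If $i$ is recessive, a larger deviation would grow without bound. This is impossible, because $|u|\le|q_i|/R$ is bounded in $x$. This proves (2).

\emph{Step 3: the classes of $X_n$.} Let $v\in\Lambda_n$ and $x\ge x_{n+1}$. The same two arguments give $\hat y(e_j)=O(e^{-cm}|\hat y|)$ for all $j$. So the remaining coordinates determine $v$. They satisfy a closed linear system, which is the base equation up to $O(Re^{-cm})$. On $[x_{n+1},x_*]$ the explicit fundamental matrix of the base equation is $e^{O(\sqrt m)}$, and its determinant is constant. Variation of constants gives the second half of (1).

For $x\ge x_*$, the matrix of the closed system is $\rho$ times a constant normal matrix, plus $o(\rho)$. The eigenvalues of the leading term are the $-3\lambda_k$ in case (P), and the $-2\lambda_a$, each twice, in case (R). Their real parts are distinct because $B$ is general. By \eqref{eq:Gasy}, at $x_*$ the base solution of $E_k$, or of any class in $\Lambda(\dD_a)_\bbC$, makes an angle $o(1)$ with the corresponding eigenspace. Its size is $\exp(-(3+o(1))\Ree\lambda_k)$, respectively $\exp(-(2+o(1))\Ree\lambda_a)$.

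As at the end of Step 1, it follows that the subspaces $V$ of Lemma \ref{lem:cone} are those of the base equation. As in Step 2, the angle then remains $o(1)$ for all $x\ge x_*$. In case (P), this and $Z'=-y(c_1)$ give (3). In case (R) we obtain, on $\Lambda(\dD_a)_\bbC$,
\begin{equation}\label{eq:block}
|\hat y|=O\big(|y(1)|+|\hat y(F)|\big),\qquad y(h)=\lambda_a\big(y(1)+o(|\hat y|)\big).
\end{equation}

\emph{Step 4: the base $\bbP^1$.} Let $g=0$ and fix $a$. Put $\xi_b=(\tau-2\pi iL_{a,b})\cdot h$ and $Q=e^{\xi_1}=e^{\xi_2}$. Then $|Q|=\eta_0^2\rho^2$, and $\Imm\xi_1\in(0,2\pi)\setminus\{\pi\}$.

We also move in the direction $\tau+wF$ with $w\le0$. If $\ch(v)$ is replaced by $e^{wF/2\pi i}\ch(v)$, this only multiplies each $N_d$ by $e^{wF\cdot d}\le1$. The replacement preserves $\Lambda(\dD_a)_\bbC$. So \eqref{eq:block} holds uniformly in $w$.

Only classes with $F\cdot d\ge1$ contribute to $F\star F$. The main term is $e^{\tau_h}\cdot1$ if $X_n$ deforms to $\bbP^1\times\bbP^1$, and $e^{\tau_h-\tau_F/2}(h-F/2)$ otherwise. All other terms have $c(d)>p$. In both cases \eqref{eq:block} gives
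\begin{equation}\label{eq:FF}
y(F\star F)=Qe^w\big(y(1)+o(|\hat y|)\big).
\end{equation}

Fix a large constant $M$, and suppose first that $|Q|\le M$. Let $f(w)=2\pi i\,Z_{\tau+wF}(L_{a,b})/z_a$. By \eqref{eq:FF},
\[
f_{ww}=Qe^w\big(f+o(1)(|f|+|f_w|)\big).
\]
By Lemma \ref{lem:conic}, as $w\to-\infty$ we have $f_w\to-1$, and $f+\xi_b+w+2\gamma$ tends to a limit of size $O(e^{-cm})$. The integral equation from $-\infty$ gives
\begin{equation}\label{eq:bessel}
f(0)=G_1(\xi_b)+o(1),\qquad f_w(0)=G_1'(\xi_b)+o(1).
\end{equation}
This proves (4) in this range. Indeed, for $\xi_1$ in a compact set we apply Lemma \ref{lem:mono}(2). For $\Ree\xi_1\ll0$, the first value is $-\xi_1+O(1)$ and the second exceeds it by nearly $2\pi i$.

For $|Q|\ge1$ we have $\eta=\eta_0$. The matrices of $c_1\star/\rho$ and $F\star/(\rho\eta_0)$ are then independent of $x$, and they commute. The first is within $o(1)$ of a normal matrix. So its spectral subspace near $2\lambda_a/\rho$ is a plane within $o(1)$ of the eigenspace of Step 3. By \eqref{eq:FF}, in the coordinates $\hat y(1),\hat y(F)$ of this plane, the second matrix is $\left(\begin{smallmatrix}0&1\\Q/|Q|&0\end{smallmatrix}\right)+o(1)$. So the plane has a uniformly well-conditioned common eigenbasis. In it $F\star$ has eigenvalues $f_b=e^{\xi_b/2}(1+o(1))$, and $c_1\star$ has some eigenvalues $u_b$.

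The same holds at $\tau+wF$, using the weight $\eta_0e^{w/2}$. Flatness gives $\partial_wu_b=\partial_xf_b$, which equals $f_b$ by homogeneity. As $w\to-\infty$, the matrix of $c_1\star$ tends to its $\nu$-graded part, for which $2\lambda_a$ is a double eigenvalue. Integrating in $w$, we get
\[
u_1-u_2=4e^{\xi_1/2}(1+o(1)).
\]
On $\Lambda(\dD_a)_\bbC$, the two eigencoordinates satisfy a closed system with matrix $-\diag(u_1,u_2)+O(1)$. The term $O(1)$ comes from differentiating the weights. So Lemma \ref{lem:cone} applies for $|Q|\ge M$, with $\delta=O(M^{-1/2})$.

The resulting line $V$ does not depend on $m$. By \eqref{eq:bessel} at large fixed values of $|Q|$, it is spanned by the $L_{a,b}$ for which $G_1(\xi_b)$ decays. The other line bundle satisfies the inequality of Lemma \ref{lem:cone}(1) at $|Q|=M$, with $\eps=O(M^{-1/2})$. So each of the two solutions stays within an angle $O(M^{-1/2})$ of its eigenline. From $|Q|=M$ onwards, $\log Z(L_{a,b})$ therefore changes by $-\int(u_b+O(1))\,dx+O(M^{-1/2})$. Since $\Imm e^{\xi_1/2}>0$ and $u_b=2\lambda_a+o(\rho)$, this completes (4).

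\emph{Step 5: the limit $t\to\infty$.} The assertions on growth rates follow from Steps 2--4 and Lemma \ref{lem:conic}. For $g\ge1$, \eqref{eq:span} follows from \eqref{eq:block}, since $y(F)=-\partial_{\tau_h}Z=O(|Z|)$ on sheaves.

In the graded gauge, the equation reads $dy/dt=(-\mathcal E+O(1/t))y$, where $\mathcal E$ is the transpose of $c_1\star_{\tau(1)}$. We apply Perron's theorem \cite[Chapter X, Section 11]{Har}. It says that the growth rates, with multiplicities, are the real parts of the eigenvalues of $-\mathcal E$. It also says that each solution approaches, in direction, the corresponding sum of generalized eigenspaces.

So the solution of an exceptional generator approaches the line of an eigencovector $\epsilon$ with a simple eigenvalue $u$. By commutativity, $\epsilon$ is an eigencovector of every quantum multiplication. It is therefore $\epsilon(1)$ times a character of the quantum ring, and $\epsilon(1)\ne0$. This gives \eqref{eq:span}, and $d\log Z/dt\to-u$.
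\end{proof}

In case (N), the first half of (1), together with (2) and the assertions of (5) for the $S_j$, is immediate from \eqref{eq:model}. There $\chi=0$ on $\Lambda_n\setminus\{0\}$.

\section{Noncommutative minimal model program for surfaces}

\subsection{The quantum central charge}
\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:mono}(1), there is a unique time $x_i^{\rm w}=ms_i+O(1)$ at which $\Xi(\tau_i)$ has phase $0$ (for left $i$) or $1$ (for right $i$). At that time $Z^0(\oO_{C_i}(-1))\in(0,1)$. Put $T_i=x_i^{\rm w}-1$ and $T_0=0$. Put $|q_{n+1}|=\rho$, which we read as $0$ in case (N).

By descending induction on $i$, we lift $Z|_{\Lambda_i}$ to a path $\sigma^{(i)}_x\in\Stab(X_i)$, for $x\ge T_i$, with two properties.
\begin{itemize}
\item[(a)] For $x\le ms_{i+1}-A$ it is geometric. For $x\le m(s_i+s_{i+1})/2$, points have phase $1+o(1)$.
\item[(b)] Each object $E$ satisfies $|\phi_x^\pm(E)|\le A_E(1+|q_{i+1}|)$, with $A_E$ independent of $m$ and $x$.
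\end{itemize}
Property (b) will follow from the construction. In the geometric range and near the walls, phases are bounded in terms of cohomological amplitude. In a gluing or a chamber, they are bounded by the phases of the components of $E$.

\emph{Step 1: the surface $X_n$.} For $x\ge T_n$ the terms $\Theta(\tau_j)$ are bounded. In case (N), the charge stays in $\uU(X_n)$ by \eqref{eq:cl} and \eqref{eq:model}.

In case (P), Proposition \ref{prop:ode}(1) puts the charge in $\bbC^*\uU(\bbP^2)$ for $x\le ms_*-A$. On a fixed compact range of $x-ms_*$, it is a small perturbation of the path of Proposition \ref{prop:plane}. So it lifts, and it enters the chamber of $(E_1,E_2,E_3)$. It stays there until $x_*$ because $|Z^{\rm b}(E_k)|\ge e^{-O(\sqrt m)}$, and afterwards by Proposition \ref{prop:ode}(3).

In case (R), Lemma \ref{lem:mono}(2) shows that the difference $\phi_2-\phi_1$ in \eqref{eq:base} increases strictly from $0$ to $\infty$. We have $\Imm\kappa\ge cm$ on $[T_n,x_*]$, and for all $x\ge T_n$ if $g\ge1$. While $\phi_2-\phi_1\le\frac12$, the class $\Imm(\zeta h+\kappa F)$ equals $(m\omega_n+xK_{X_n})/2\pi+O(1)$, and its fibre degree is bounded below by a positive constant. So it is ample with square at least $cm$, and the charge lies in $\bbC^*\uU(X_n)$. Proposition \ref{prop:ruled} continues the lift to $\sigma_1*\sigma_2$, up to $x_*$.

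If $g\ge1$, it continues for all $x$ by Lemma \ref{lem:conic}. If $g=0$, we continue each $\sigma_a$ in the chamber of $(L_{a,1},L_{a,2})$, by Proposition \ref{prop:ode}(4). All sheaves on $C$ then have $\sigma_a$-phases $\phi_a+o(\rho)$, while $\phi_2-\phi_1\ge c\rho$. So the pair remains separated.

\emph{Step 2: from $X_i$ to $X_{i-1}$.} Let $T_{i-1}\le x\le x_i^{\rm w}+\eps$, with $\eps>0$ small and fixed. By \eqref{eq:small}, \eqref{eq:model} and Proposition \ref{prop:ode}(1), the charge on $\Lambda_{i-1}$ is $Z^{\rm cl}_{X_{i-1}}+O(1)$, and $Z(\pt)=-1+O(e^{-cm})$. After normalization, its parameters in \eqref{eq:Z} are
\[
\omega(x)=\frac{m\omega_{i-1}+xK_{X_{i-1}}}{2\pi}+O(1),\qquad\alpha=\frac{\omega(x)^2}2+O(m),\qquad\beta=O(m).
\]
The class $\omega_{i-1}+sK_{X_{i-1}}$ is ample for $0\le s<s_i$, and at $s_i$ it is the pullback of an ample class. A class near that pullback is ample as soon as it is positive on $C_i$. Also $\omega(x)^2\ge cm^2$. So the charge lies in $\uU(X_{i-1})$ whenever $\omega(x)\cdot C_i>0$. This holds for $x\le x_i^{\rm w}-\eps$, and it fails at $x_i^{\rm w}+\eps$. Wherever $\omega(x)\cdot C_i=0$ in between, Proposition \ref{prop:wall} applies. So the lift reaches the gluing of $S_i$ with $\sigma^{(i)}$, on the side given by $i$.

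For later times it suffices, by Lemma \ref{lem:glue}, to check \eqref{eq:sep}. Suppose that $i$ is left; the other case is symmetric. By Lemma \ref{lem:mono}(1) and Proposition \ref{prop:ode}(1),(2), we have $Z(S_i)\neq0$ and $\phi_x(S_i)\le-c|q_i|$ for $x\ge x_i^{\rm w}+\eps$. Up to $m(s_i+s_{i+1})/2$, the inequality \eqref{eq:sep} follows from (a). Afterwards it follows from (b), since $|q_i|\ge e^{cm}(1+|q_{i+1}|)$. This completes the induction and proves (1).

\emph{Step 3: quasi-convergence.} For large $t$, $\sigma_t$ is an iterated gluing of paths on the components listed in (3). By Proposition \ref{prop:ode} and Lemma \ref{lem:conic}, each component has an exponent $u$ such that its objects have $\pi\phi_t^\pm=-t\Imm u+o(t)$. For $\dD^b(X_n)$ in case (N), $u=0$. The numbers $-\Imm u$ increase strictly from left to right. So the HN filtration of a fixed object is eventually the concatenation of those of its components. In particular, every limit semistable object lies in a single component.

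Condition (Q1) can now be checked on each component. It is clear for exceptional objects. On $\dD^b(C)$, we group the slope HN factors by their limiting phase relative to $\phi_a$. In case (N) with $K_{X_n}\not\equiv0$, it is Proposition \ref{prop:nef}. If $K_{X_n}\equiv0$, the path converges in $\Stab(X_n)$, and we use the HN filtrations of the limit.

Consider (Q2). For objects in different components, $\ell=(u'-u)t+o(t)$ with $u\ne u'$. For objects in the same component, the ratio of charges has the form $(p_1(x)+o(1))/(p_2(x)+o(1))$ with nonzero polynomials $p_1,p_2$. This follows from Lemma \ref{lem:conic} or from \eqref{eq:model}. In the latter, when $K_{X_n}\not\equiv0$, the polynomial part could vanish only in rank zero, where it is the whole charge. Thus $\ell=k\log x+\text{const}+o(1)$ with $k\in\bbZ$. This proves (Q2). It also shows that phase differences are bounded exactly within components, which proves (3).

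\emph{Step 4: the spanning condition.} By Proposition \ref{prop:ode}(5), each $\{\chi\le\chi_0\}$ is spanned by the classes of some of the components. Exceptional generators and semistable sheaves on $C$ are eventually semistable, and they satisfy \eqref{eq:span}. In case (N), we use the line bundles of Proposition \ref{prop:nef}, or the stable objects of the limit if $K_{X_n}\equiv0$. For these, $|Z|$ is bounded below and $\|y\|_t=|Z|+O(x/t)$.
\end{proof}

\subsection{The truncated equation of a contraction}
\begin{proof}[Proof of Theorem \ref{thm:rel}]
Composing a fundamental solution with a twist, we may assume that all $k_j=0$. Suppose that $\Ree\psi\cdot e_j<1$ for all $j$. By \eqref{eq:pos} and relative nefness, the truncated equation is the model equation, with $q_j=\lambda_jt$ and $\lambda_j=e^{-\psi\cdot e_j}$. We require that $\Imm\lambda_j<0$ for left $j$ and $\Imm\lambda_j>0$ for right $j$. We also require the ratios $|\Imm\lambda_j/\Imm\lambda_{j+1}|$ to be large. These conditions are open, and they can be met for any $\Ree\psi$.

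Put $c_1'=c_1(X_n)$. The general solution has $y(\pt)=p$, and $y(D)=y_D-p(c_1'\cdot D)x$ for $D\in\NS(X_n)$, and
\[
y(1)=y_0-x\,y_{c_1'}+\tfrac12p\,(c_1')^2x^2+\sum_j\big(p\,\Theta(\tau_j)+b_j\,\Xi(\tau_j)\big).
\]
A fundamental solution is a choice of the constants $y_0$, $y_D$, $p$, $b_j$ as a basis of linear forms on $\Lambda(X)_\bbC$, with $D$ running over a basis of $\NS(X_n)_\bbC$.

Choose $t_0$ so large that $d\arg\Xi(\tau_j)/dt$ is close to $\Imm\lambda_j$, in ratio, for $t\ge t_0$. Let $b_j$ be the multiple of $a_j$ for which $Z_{t_0}(S_j)=i\eps_j$, where $0<\eps_1\ll\dots\ll\eps_n\ll1$. The other constants will depend only on $v'$.

Let $W=-\int e^{-iH}\ch$, with $H$ ample on $X_n$ and $H^2\gg n$. Choose $W_1,W_2$ close to $W$ so that the three forms are independent, and let $0<\eps\ll\eps_1$. Put $y_0=W$, and put $y_{c_1'}=-\eps W_1$ if $c_1'\not\equiv0$. Put $p=2\eps W_2/(c_1')^2$ if $(c_1')^2\ne0$, and $p=\eps W_2$ otherwise. Complete these forms to a basis.

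On $\Lambda_n$, divide the charge by $1$, $1+\eps x$ or $1+\eps x+\eps x^2$, according to the case. The result stays close to $W$ and converges. So it lifts to a geometric path that converges in $\Stab(X_n)$ after real rescaling.

We now repeat Step 2 of the previous proof. The phase of $S_j$ starts at $\frac12$ and reaches $0$ or $1$ at a time $t_j$, with $t_j-t_0$ close to $\pi/(2|\Imm\lambda_j|)$ in ratio. Until shortly after $t_i$, the normalized charge on $X_{i-1}$ has
\[
\omega=H-\sum_{j\ge i}\Imm Z(S_j)\,e_j+O(\eps),
\]
while $\alpha-\omega^2/2$ and $\beta$ are $O(n)$. By the choice of the $\eps_j$, this class is ample whenever it is positive on $C_i$. So Proposition \ref{prop:wall} leads into the gluing.

Property (b) now reads $|\phi_t^\pm(E)|\le A_E(1+|\Imm\lambda_{i+1}|(t-t_0))$, with $A_E$ independent of $\psi$ and $\lambda_{n+1}=0$. Up to $(t_0+t_{i+1})/2$, the inequality \eqref{eq:sep} holds because $\sigma^{(i)}$ is geometric. Afterwards it holds because $|\Imm\lambda_i/\Imm\lambda_{i+1}|$ is large. This gives the lift, which is geometric at $t_0$.

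The exponents of the components are $-\lambda_1,\dots,-\lambda_n$ and $0$, and their imaginary parts are distinct. Quasi-convergence and \eqref{eq:sod} follow as in Step 3. By the explicit solution, each $\{\chi\le\chi_0\}$ is spanned by some of the $S_j$, together with $\Lambda_n$ if $\chi_0\ge0$. The $S_j$ and the stable objects of the limit on $X_n$ are eventually semistable and satisfy \eqref{eq:span}. This proves the spanning condition.
\end{proof}

\end{document}
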